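\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theosin}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{quest}{Question}

\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\renewcommand{\SS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[Nearly optimal cell decompositions]{Nearly optimal cell decompositions in o-minimal and $p$-adic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

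\begin{abstract}
We determine, up to a factor $n^\eps$, how many instances of a strong honest definition are needed over $n$ parameters in an o-minimal structure. Any $n$ members of a definable family of subsets of a $d$-dimensional set admit a compatible partition into $O(n^{d+\eps})$ cells, all taken from a single definable family. For the real field this settles the exponent in the decomposition problem for semialgebraic arrangements. The exponent $d$ also holds for weakly o-minimal theories and for the $p$-adic field.

We deduce nearly optimal cuttings, Zarankiewicz bounds with the semialgebraic exponents, and the conjectured bound for overlays of lower envelopes. We also show that the classical vertical decomposition can have $n^{2d-4}$ cells, so that it cannot give these results.
\end{abstract}

\maketitle

\section{Introduction}

Cell decomposition is the basic tool for describing types in tame structures. Let $\M$ be an o-minimal structure and let $X$ be a definable set of dimension $d$. Baro, Fernando and Palac\'in \cite{BFP22} approach the types concentrated in $X$ from two sides. On the geometric side they work in Pillay's o-minimal spectrum. They bound the length of chains of specializations by the dimension, and they thicken cells to show that externally definable sets are traces of open definable sets. On the NIP side they use the honest definitions of Chernikov and Simon \cite{CS13} to describe Simon's retraction onto the finitely satisfiable types. Over finite sets of parameters, cells and honest definitions come together. This leads to a quantitative question, which is our subject.

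Fix a formula $\phi(x,y)$ and a set $B$ of $n$ parameters. There are $O(n^d)$ complete $\phi$-types over $B$ concentrated in $X$ \cite{ADHMS16}, but describing one of them may require all $n$ parameters. A \emph{strong honest definition} is a formula $\theta(x,z)$, independent of $B$, such that every point satisfies an instance of $\theta$, with parameters in $B$, that implies its $\phi$-type over $B$. Such formulas exist exactly in distal theories \cite{CS15}, which include the o-minimal and the $p$-adic ones. The question is:

\emph{Does the dimension of $X$ also govern the number of instances of $\theta$ that are needed to cover $X$?}

For the real field this is the \emph{decomposition problem} of computational geometry: to cut an arrangement of $n$ algebraic hypersurfaces of bounded degree in $\R^d$ into about $n^d$ cells of bounded complexity (see \cite{AM94,SA95}). Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS91} introduced the vertical decomposition and obtained the exponent $2d-3$ for $d\ge3$. Koltun \cite{Kol04} lowered it to $2d-4$ for $d\ge4$. To our knowledge this is the best earlier bound, so that the problem was open for $d\ge5$; see \cite{AES24} for recent work in dimensions three and four. In model theory the known exponents are $2d-2$ for o-minimal expansions of fields \cite{CGS20}, $2d-1$ for weakly o-minimal theories, and $3d-2$ for $\Q_p$ \cite{And}. Our main result is:

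\begin{theosin}[Theorems \ref{T:wom} and \ref{T:padic}, Corollary \ref{C:omin}]
Let $\M$ be o-minimal, let $X$ be a definable set of dimension $d$ and let $\F$ be a definable family of subsets of $X$. There is a definable family $\C$ of cells such that, for every $\eps>0$ and all $S_1,\dots,S_n\in\F$, the set $X$ has a partition into $O(n^{d+\eps})$ members of $\C$, each contained in or disjoint from each $S_i$. The exponent $d$ cannot be lowered.

With definable sets in place of cells, the same bound holds for $X=M^d$ in a weakly o-minimal theory. It holds for $X=\Q_p^d$ if the pieces are allowed to overlap.
\end{theosin}

The family $\C$ does not depend on $\eps$. Thus semialgebraic arrangements have decompositions into $n^{d+o(1)}$ semialgebraic cells of constant complexity.

The proof is by induction on $d$. The inductive step rests on a separation theorem, which concerns sets that need not be definable at all. The following is a special case.

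\begin{theosin}[Theorem \ref{T:sep}]
Let $\M$ be o-minimal and let $U_1,\dots,U_n$ be arbitrary subsets of $M^d$. Suppose that any two of them are contained in disjoint members of a fixed definable family. Then $M^d$ has a partition into $O(n^{d+\eps})$ uniformly definable sets, each meeting at most one $U_i$.
\end{theosin}

A decomposition for all the $n^2$ separating sets would give the exponent $2d$. We avoid this loss as follows. We first find a bounded number of large cells such that \emph{every} separating set crosses few of them. As their number is bounded, almost every $U_i$ meets exactly the same cells as some other $U_j$. All of these cells are crossed by the set separating $U_i$ from $U_j$, so there are few of them. Iterating produces pieces described by $O(\log n)$ sets. Each piece can then be decomposed again, at a polylogarithmic cost, and this restores bounded complexity.

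Among the consequences, we extend the Zarankiewicz bound of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ17} from semialgebraic graphs to all weakly o-minimal theories (Corollary \ref{C:zar}). We also bound the overlay of lower envelopes in every dimension (Corollary \ref{C:overlay}). Finally, the vertical decomposition itself has been conjectured to have $O(n^{d+\eps})$ cells. This fails for $d\ge5$, and Koltun's exponent is sharp.

\begin{theosin}[Proposition \ref{P:vd}]
For $d\ge3$ there are arrangements of $O(n)$ hypersurfaces of degree at most two in $\R^d$ whose vertical decomposition has at least $n^{2d-4}$ cells.
\end{theosin}

Several ingredients are borrowed. Obtaining cuttings from nets goes back to Clarkson and to Haussler and Welzl \cite{HW87}, and obtaining covers from nets to Br\"onnimann and Goodrich \cite{BG95}. Our use of the minimax theorem is the reweighting method of Chazelle and Welzl \cite{CW89} and of Matou\v{s}ek \cite{Mat92}. Hierarchies of cuttings of bounded size are due to Chazelle \cite{Cha93}. Agarwal, Aronov, Ezra and Zahl \cite{AAEZ21} used such a hierarchy, built from Guth's polynomial partitions \cite{Gut15}, to obtain a point location structure of size $O(n^{d+\eps})$ without decomposing the arrangement. Polynomial partitions are not available in our generality. The paper \cite{BFP22} provides the setting, but none of its results is needed in the proofs.

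Section \ref{S:prel} contains the definitions and the standard tools. In Section \ref{S:sep} we prove the separation theorem, for an arbitrary NIP structure. Section \ref{S:main} carries out the induction, for weakly o-minimal theories in Subsection \ref{SS:wom} and for $\Q_p$ in Subsection \ref{SS:padic}. The consequences and the lower bound are in Section \ref{S:rel}.

\section{Decompositions and their exponent}\label{S:prel}

Throughout, $\M$ is an NIP structure and $X$ is a nonempty definable set. Definable means definable with parameters. Weakly o-minimal theories and the field $\Q_p$ are NIP (see \cite{ADHMS16}).

\subsection{Definable families}
A \emph{definable family} is a collection $\{\phi(M,b):b\in Y\}$ with $Y$ definable. A finite union of definable families is again one. The constants implied by $O(\cdot)$ may depend on the definable families, on $\eps$ and on the integers declared to be fixed. They never depend on $n\ge2$ or on the chosen members of the families.

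\begin{definition}\label{D:exp}
A set $S$ \emph{crosses} a set $\Delta$ if both $\Delta\cap S$ and $\Delta\setminus S$ are nonempty. A \emph{decomposition} for a finite collection $\SS$ of subsets of $X$ is a finite cover of $X$ by nonempty subsets, none of which is crossed by a member of $\SS$.

We say that $X$ has \emph{exponent} $\rho\ge0$ if for every definable family $\F$ of subsets of $X$ there is a definable family $\C$ with the following property: for every $\eps>0$, each $\SS\subset\F$ of size at most $n$ has a decomposition into $O(n^{\rho+\eps})$ members of $\C$. We call $\C$ a \emph{witness} for $\F$. The exponent is \emph{strict} if the decompositions can be taken to be partitions.
\end{definition}

\begin{remark}
Each piece of a decomposition for $\{\phi(M,b):b\in B\}$ implies a complete $\phi$-type over $B$. Hence there are at least as many pieces as $\phi$-types.

The distal cell decompositions of \cite{CGS20,And} satisfy one more requirement: whether a set is used as a piece is decided by testing it against each $b\in B$ separately. We do not require this, and our pieces are chosen using the whole of $B$. In the cutting lemma below this costs only a logarithmic factor.
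\end{remark}

\subsection{Nets and covers}
For $R\subset Y\times Z$ we write $R_y\subset Z$ and $R^z\subset Y$ for the fibers. Since $\M$ is NIP, the theorems of Haussler--Welzl, Vapnik--Chervonenkis and Sauer--Shelah give the following (see \cite{HW87} and \cite[Ch.\,10]{Mat02}).

\begin{fact}\label{F:vc}
Let $R\subset Y\times Z$ be definable. There is a constant $c$ such that the following hold for every finitely supported probability measure $\pi$ on $Y$ and every $0<\eta\le1/2$.
\begin{enumerate}[(i)]
\item Some subset of the support of $\pi$ of size at most $c\eta^{-1}\log\eta^{-1}$ meets every $R^z$ with $\pi(R^z)\ge\eta$.
\item There is a sequence $y_1,\dots,y_L$ in the support of $\pi$, with $L\le c\eta^{-2}\log\eta^{-1}$, such that for every $z$ the proportion of its terms in $R^z$ is within $\eta$ of $\pi(R^z)$.
\item The sets $R^z$ have at most $n^c$ traces on any $n$ elements of $Y$.
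\end{enumerate}
\end{fact}

We apply this to relations such as ``$S$ crosses $\Delta$'', where $S$ and $\Delta$ range over definable families. These are definable relations between the parameters. We also need von Neumann's minimax theorem.

\begin{fact}\label{F:minimax}
Let $R\subset Y\times Z$ with $Y$ and $Z$ finite and nonempty. Suppose that for every probability measure $\pi$ on $Y$ there is $z\in Z$ with $\pi(R^z)\le t$. Then there is a probability measure $\lambda$ on $Z$ with $\lambda(R_y)\le t$ for all $y\in Y$. The same holds with $\ge$ in both places.
\end{fact}

\begin{lemma}\label{L:cut}
Assume that $X$ has exponent $\rho$ and let $\C$ be a witness for $\F$. For every finitely supported probability measure $\pi$ on $\F$ and every $r\ge2$, there is a cover of $X$ by $O(r^{\rho+\eps})$ members of $\C$, each crossed by a subset of $\F$ of measure at most $1/r$. It is a partition if the exponent is strict.
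\end{lemma}
\begin{proof}
By Fact \ref{F:vc}(i) there is a subset $\SS'$ of the support of $\pi$, of size $O(r\log r)$, such that a member of $\C$ crossed by a set of measure at least $1/r$ is crossed by a member of $\SS'$. Take a decomposition for $\SS'$.
\end{proof}

\begin{lemma}\label{L:cover}
Let $\G$ be a finite subset of a definable family $\C$ and let $Q\ge2$. Suppose that every finitely supported probability measure on $X$ gives mass at least $1/Q$ to some member of $\G$. Then $O(Q\log Q)$ members of $\G$ cover $X$.
\end{lemma}
\begin{proof}
Choose a point in each atom of the Boolean algebra of subsets of $X$ generated by $\G$. By Fact \ref{F:minimax} there is a probability measure $\lambda$ on $\G$ with $\lambda\{\Delta:x\in\Delta\}\ge1/Q$ for each chosen point $x$, and hence for every $x\in X$. Apply Fact \ref{F:vc}(i) to $\lambda$.
\end{proof}

\section{Separated families}\label{S:sep}

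In this section we assume that $X$ has exponent $\rho$, and we fix an integer $k\ge2$.

\begin{definition}
A finite indexed family $(U_i)$ of arbitrary subsets of $X$ is \emph{$k$-separated} by a collection $\F$ if for any $k$ distinct indices $i_1,\dots,i_k$ there are $S_1,\dots,S_k\in\F$ with $U_{i_j}\subset S_j$ for all $j$ and $S_1\cap\dots\cap S_k=\emptyset$. We call the $U_i$ \emph{regions} and the $S_j$ \emph{separators}.
\end{definition}

\begin{theorem}\label{T:sep}
For every definable family $\F$ of subsets of $X$ there is a definable family $\C$ with the following property. Let $\eps>0$, and let at most $n$ members of $\F$ and a family of at most $n$ regions $k$-separated by $\F$ be given. Then $X$ is covered by $O(n^{\rho+\eps})$ members of $\C$, each of which is crossed by none of the given members of $\F$ and meets fewer than $k$ regions. If the exponent is strict, the cover can be taken to be a partition.
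\end{theorem}

Fix $\F$ and a witness $\C_1$ for it. A \emph{task} consists of a finite list of members of $\F$ and a family of regions $k$-separated by $\F$. Both are called its \emph{items}. An item of the first kind is \emph{active} on a set $\Delta$ if it crosses $\Delta$, and a region is \emph{active} on $\Delta$ if it meets $\Delta$. An item that is inactive on $\Delta$ is inactive on every subset of $\Delta$. Any subcollection of the items of a task is again a task.

\subsection{One step}
The following observation is the reason why regions cost no more than definable sets.

\begin{lemma}\label{L:twins}
Let $(U_i)$ be $k$-separated by $\SS$. Let $\Delta_1,\dots,\Delta_L$ be sets such that every member of $\SS$ crosses at most $\ell$ of them. Then all but at most $k2^L$ regions meet at most $k\ell$ of the sets $\Delta_l$.
\end{lemma}
\begin{proof}
Put $J_i=\{l:U_i\cap\Delta_l\ne\emptyset\}$. Since $J_i$ takes at most $2^L$ values, all but at most $k2^L$ indices belong to a set of $k$ distinct indices $i_1,\dots,i_k$ with a common value $J$. Let $S_1,\dots,S_k\in\SS$ be separators for these indices. If $l\in J$, then $\Delta_l$ meets every $S_j$. It is not contained in all of them, as their intersection is empty. So some $S_j$ crosses $\Delta_l$, and therefore $|J|\le k\ell$.
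\end{proof}

\begin{lemma}\label{L:step}
For every $\eps>0$ there are $r\ge2$ and $n_0$ such that, for each task with $n\ge n_0$ items, $X$ is covered by at most $r^{\rho+\eps}$ members of $\C_1$, on each of which at most $n/r$ items are active.
\end{lemma}
\begin{proof}
Let $D\ge6k$ be an integer, to be chosen at the end. Let $\SS\subset\F$ be a finite collection containing the items of the first kind and a choice of separators for every $k$ regions. We shall have $n_0\ge k$, so $\SS$ is nonempty.

Fix for each subset of $\SS$ a decomposition of least size into members of $\C_1$, and let $\G$ be the finite collection of all their pieces. By the proof of Lemma \ref{L:cut} there is a number $Q=O(D^{\rho+\eps/2})$, with $Q\ge2$ and independent of the task, with the following property. For every probability measure $\pi$ on $\SS$, the set $X$ is covered by at most $Q$ members of $\G$, each crossed by a set of $\pi$-measure at most $1/D$.

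Let $\mu$ be a finitely supported probability measure on $X$, and put
\[
\G_\mu=\{\Delta\in\G:\mu(\Delta)\ge1/Q\}.
\]
Each of the covers above contains a member of $\G_\mu$. By Fact \ref{F:minimax} there is a probability measure $\lambda$ on $\G_\mu$ such that
\[
\lambda\{\Delta: S\text{ crosses }\Delta\}\le1/D\qquad\text{for every }S\in\SS.
\]
By Fact \ref{F:vc}(ii) there are $\Delta_1,\dots,\Delta_L\in\G_\mu$ such that every $S\in\SS$ crosses at most $2L/D$ of them. Here $L\le L_0$, where $L_0$ depends only on $D$, $\F$ and $\C_1$.

By Lemma \ref{L:twins}, all but at most $k2^{L_0}$ items are active on at most $2kL/D$ of the sets $\Delta_l$. Set $n_0=D2^{L_0}$. On average over $l$, the number of items active on $\Delta_l$ is at most
\[
2kn/D+k2^{L_0}\le 3kn/D.
\]
Put $r=D/3k$, and let $\G^*$ be the collection of those members of $\G$ on which at most $n/r$ items are active. It does not depend on $\mu$, and we have shown that every $\mu$ gives mass at least $1/Q$ to one of its members. By Lemma \ref{L:cover}, $O(Q\log Q)$ members of $\G^*$ cover $X$. This number is at most $r^{\rho+\eps}$ if $D$ is large enough.
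\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{T:sep}]
Let $\C$ be a witness for the definable family $\F\cup\C_1$. It does not depend on $\eps$. Fix $\eps$ and take $r$ and $n_0$ from Lemma \ref{L:step}.

We build a finite tree. Each node carries a set $Y\subset X$ and a subtask that includes all the items active on $Y$. The root carries $X$ and the whole task. A node whose subtask has fewer than $n_0$ items is a leaf. At any other node, let $\Delta_1,\dots,\Delta_m$ be the cover that Lemma \ref{L:step} gives for its subtask. The $l$-th child of the node carries the set
\[
(Y\cap\Delta_l)\setminus(\Delta_1\cup\dots\cup\Delta_{l-1})
\]
and those items of the subtask that are active on $\Delta_l$.

The sets at the leaves partition $X$. The number of items is divided by at least $r$ at each step, so the height of the tree is at most $h=1+\log_r(2n)$. Hence there are at most $r^{(\rho+\eps)h}=O(n^{\rho+\eps})$ leaves.

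The set $Y$ at a leaf is a Boolean combination of at most $hr^{\rho+\eps}=O(\log n)$ members of $\C_1$. To these add the items of the first kind in its subtask, and separators for every $k$ regions in its subtask. This adds a bounded number of members of $\F$. The resulting collection has a decomposition into $O((\log n)^{\rho+1})$ members of $\C$. Each piece is contained in $Y$ or disjoint from it, and we keep those contained in $Y$. They cover $Y$, and they partition $Y$ in the strict case.

A piece that we keep is crossed by no item of the first kind. If it met $k$ regions, these would belong to the subtask of the leaf. The piece would then be contained in each of their separators, which is impossible. Altogether we have kept $O(n^{\rho+\eps}(\log n)^{\rho+1})$ pieces. Since $\eps$ is arbitrary, the result follows.
\end{proof}

\begin{remark}
The factor $n^\eps$ cannot simply be deleted from Theorem \ref{T:sep}, even for $X=\R$. The lower envelope of $n$ segments in the plane can have a superlinear number of pieces \cite{SA95}, and the sets on which the different segments are strictly lowest form a $2$-separated family.
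\end{remark}

\section{The exponent is the dimension}\label{S:main}

In both subsections we argue by induction on the number of variables. The one-point set $M^0$ has strict exponent $0$. We write the points of $M^{e+1}$ as $(u,z)$, with $u\in M^e$ and $z\in M$. A \emph{cylinder} is a set $A\times M$ with $A\subset M^e$.

\subsection{Weakly o-minimal theories}\label{SS:wom}
Recall that a theory of linearly ordered structures is \emph{weakly o-minimal} if in every model each definable subset of the line is a finite union of convex sets. By compactness, the number of convex sets is bounded in definable families. O-minimal structures have weakly o-minimal theories, and so do their expansions by all externally definable sets \cite{BP98}.

\begin{theorem}\label{T:wom}
If the theory of $\M$ is weakly o-minimal, then $M^d$ has strict exponent $d$.
\end{theorem}
\begin{proof}
Assume that $M^e$ has strict exponent $e$, and let $\F$ be a definable family of subsets of $M^{e+1}$.

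We first reduce to sets whose fibers are initial segments of $M$. Let $N$ bound the number of convex components of the fibers $S_u$ for $S\in\F$. For $1\le j\le2N$, consider the set of all $(u,z)$ for which there are no $z_0<\dots<z_j\le z$ along which membership in $S_u$ alternates. Its fibers are initial segments. The set $S$ is a Boolean combination of these $2N$ sets and of the cylinder over the set of those $u$ for which $S_u$ contains a nonempty initial segment. The fibers of a cylinder are initial segments too. So we may assume that all the fibers of members of $\F$ are initial segments, and that $\emptyset,M^{e+1}\in\F$.

Let $S^1,\dots,S^n\in\F$, and put $S^0=\emptyset$ and $S^{n+1}=M^{e+1}$. For each $u$ the fibers $S^j_u$ form a chain under inclusion. Given $(u,z)$, consider the largest fiber $S^i_u$ that does not contain $z$, with $i$ as small as possible, and put $(u,z)$ in $Z_i$. The sets $Z_0,\dots,Z_n$ partition $M^{e+1}$. It suffices to partition each $Z_i$ into $O(n^{e+\eps})$ uniformly definable sets that are crossed by no $S^j$.

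Fix $i$, and for $0\le j\le n+1$ put
\[
A_j=\{u:S^i_u\subsetneq S^j_u\},\qquad E_j=\{u:S^i_u=S^j_u\}.
\]
By the choice of $i$, for $(u,z)\in Z_i$ we have
\begin{equation}\label{E:value}
(u,z)\in S^j\iff u\in A_j.
\end{equation}
Write $j<_ul$ if $S^j_u\subsetneq S^l_u$, or if $S^j_u=S^l_u$ and $j<l$. Let $U_j$ be the set of those $u$ for which $j$ is the $<_u$-least index with $u\in A_j$. The sets $U_j$ partition $A_{n+1}$. For $j\ne l$, the set
\[
T_{jl}=\{u\in A_j: u\notin A_l\text{ or }j<_ul\}
\]
contains $U_j$, and $T_{jl}\cap T_{lj}=\emptyset$. The sets $A_j$, $E_j$ and $T_{jl}$ belong to a definable family that depends only on $\F$. By Theorem \ref{T:sep} with $k=2$, there is a partition of $M^e$ into $O(n^{e+\eps})$ uniformly definable sets $\sigma$, each of which is crossed by no $A_j$ and no $E_j$, and meets at most one $U_j$.

The fiber of $Z_i$ over $u$ is nonempty exactly when $u\in A_{n+1}$ and $u\notin E_j$ for all $j<i$. In that case it equals $S^j_u\setminus S^i_u$, where $u\in U_j$. Thus either $Z_i\cap(\sigma\times M)$ is empty, or $\sigma\subset U_j$ for some $j$ and
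\[
Z_i\cap(\sigma\times M)=(\sigma\times M)\cap(S^j\setminus S^i).
\]
These sets belong to a definable family that depends only on $\F$. By \eqref{E:value}, none of them is crossed by any of $S^1,\dots,S^n$.
\end{proof}

\begin{remark}
The proofs of Theorems \ref{T:sep} and \ref{T:wom} form new parameters only by concatenating old ones and adding fixed ones. So, by induction, the pieces for $\{\phi(M,b):b\in B\}$ are instances of finitely many fixed formulas, with parameters in $B$. In other words, they are instances of a strong honest definition.
\end{remark}

\begin{cor}\label{C:omin}
Let $\M$ be o-minimal and let $X$ be a definable set of dimension $d$. Then $X$ has strict exponent $d$, with witnesses consisting of cells, and it has no smaller exponent.
\end{cor}
\begin{proof}
We use cell decomposition \cite[Ch.\,3]{vdD98}. The set $X$ is a finite disjoint union of sets in definable bijection with open subsets of powers $M^{e}$ with $e\le d$. So it has strict exponent $d$ by Theorem \ref{T:wom}. Now decompose the total space of a witness into cells, with the parameter variables first. This partitions each of its members into boundedly many uniformly definable cells.

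Finally, $X$ contains a definable copy of an open box of $M^d$. Taking $n$ half-spaces in each coordinate direction cuts this box into $(n+1)^d$ parts.
\end{proof}

\subsection{The $p$-adic field}\label{SS:padic}
Let $M=\Q_p$, let $v$ be its valuation and let $P_N$ be the group of nonzero $N$-th powers. Macintyre's quantifier elimination and Denef's cell decomposition give the following.

\begin{fact}[\cite{Den86}]\label{F:denef}
Every definable subset of $M^m\times M$ is a finite union of sets
\[
\{(y,z): y\in A,\ v(a_1(y))\mathrel{\square_1}v(z-c(y))\mathrel{\square_2}v(a_2(y)),\ z-c(y)\in\lambda P_N\}.
\]
Here $A$, $a_1$, $a_2$ and $c$ are definable, $\lambda\in M$, $N\ge2$, and each $\square_i$ is $<$, $\le$ or no condition.
\end{fact}

Given $N$, call $\chi(a)=aP_N$ the \emph{color} of $a\in M$. There are finitely many colors. By Hensel's lemma there is an integer $\kappa\ge1$ such that
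\begin{equation}\label{E:color}
v(b)\ge v(a)+\kappa\implies\chi(a+b)=\chi(a).
\end{equation}
Inequalities between valuations can be expressed by colors. Indeed, let $a\ne0$. Then $v(z-c)\ge v(a)$ if and only if two of the numbers $v(z-c-ja)$, with $0\le j<p^2$, are finite and incongruent modulo $N$. For they are all equal if $v(z-c)<v(a)$, and otherwise both $v(a)$ and $v(a)+1$ occur among them.

\begin{theorem}\label{T:padic}
The set $\Q_p^d$ has exponent $d$.
\end{theorem}
\begin{proof}
Assume that $M^e$ has exponent $e$. Apply Fact \ref{F:denef} to the total space of a definable family of subsets of $M^{e+1}$, with a common $N$. By the preceding paragraph, the problem becomes the following. We are given functions $c_1,\dots,c_n:M^e\to M$ and sets $A_1,\dots,A_n\subset M^e$ from fixed definable families. Say that $i$ is \emph{active} on $\Delta\subset M^{e+1}$ if $\chi(z-c_i(u))$ or the truth value of $u\in A_i$ is not constant on $\Delta$. We must cover $M^{e+1}$ by few uniformly definable sets with no active index. We omit the argument $u$ from now on.

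Let $1/\eps$ be an integer. Given a finitely supported probability measure $\mu$ on $M^{e+1}$, we find a set with no active index and of mass at least a constant times $n^{-e-1-O(\eps)}$. The constant in the exponent depends only on $e$. The set will belong to a fixed definable family. It will also come from a finite list independent of $\mu$, once a decomposition of $M^e$ has been fixed for each of the finitely many tasks that can arise. Lemma \ref{L:cover} then finishes the proof.

Suppose that half of the mass lies on the graphs of the $c_i$. Choose the heaviest graph, say that of $c_i$, and decompose $M^e$ so that all the $A_j$ and all the $\chi(c_i-c_j)$ are constant on the pieces. The part of the graph over one of the pieces is as required. So we may assume that no point of the support lies on a graph.

\emph{Step 1: localization.} For a point $(u,z)$ of the support put
\[
\gamma=\max_iv(z-c_i),\qquad w_l=|\{i:v(z-c_i)\ge\gamma-l\kappa\}|.
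\]
Since $1\le w_0\le w_1\le\dots\le n$, there is $l<1/\eps$ with $w_{l+1}\le n^\eps w_l$. Let $w$ be the power of two with $w\le w_l<2w$. Keeping a fraction $1/O(\log n)$ of the mass, we may assume that $l$ and $w$ are the same for all points.

Choose an index $o$ uniformly at random. Independently, form a set $I$ by including each index with probability $q=1/(8n^\eps w)$. For a given point, the following four events occur simultaneously with probability at least $w/4n$:
\begin{enumerate}[(a)]
\item $v(z-c_o)\ge\gamma-l\kappa$;
\item $v(z-c_i)<\gamma-(l+1)\kappa$ for all $i\in I$;
\item $|I|\le n/w$;
\item if no index in $I$ is active on a member of the definable family containing the sets $\Delta_1$ below, then at most $m=O(q^{-1}\log n)$ indices are active on it.
\end{enumerate}
Indeed, (a) has probability at least $w/n$ and is independent of the other three. Each of these fails with probability at most $1/4$. For (b) this follows from $w_{l+1}<2n^\eps w$, for (c) from Markov's inequality, and for (d) from Fact \ref{F:vc}(iii) and a union bound. So we can fix $o$ and $I$ satisfying (c) and (d) such that (a) and (b) hold on a fraction $w/4n$ of the mass. We keep only these points.

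Put $\delta_i=v(c_i-c_o)$ and $\eta=v(z-c_o)$. Our points satisfy $\gamma-l\kappa\le\eta\le\gamma$, and $\eta\ge\delta_i+\kappa$ for $i\in I$. Consider the regions of $M^e$ on which a given $i\in I$ is the least index maximizing $\delta_i$. They are $2$-separated by comparisons of the $\delta_i$. By Theorem \ref{T:sep}, $M^e$ is covered by $O((n/w)^{e+\eps})$ uniformly definable sets $\sigma$ on which this index $i(\sigma)$ is constant, as are $A_i$ and $\chi(c_o-c_i)$ for $i\in I$. Our points are covered by the sets
\[
\Delta_1=\{(u,z):u\in\sigma,\ \eta\ge\delta_{i(\sigma)}+\kappa\},
\]
where the inequality is omitted if $I=\emptyset$. By \eqref{E:color} no $i\in I$ is active on $\Delta_1$. Choose the heaviest $\Delta_1$ and keep only the points in it. By (d), the set $J$ of indices active on $\Delta_1$ has at most $m=O(wn^\eps\log n)$ elements.

\emph{Step 2: the remaining indices.} We cover our points by $O(m^{e+1+\eps})$ uniformly definable sets $\Delta_2$ on which no index of $J$ is active.

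Consider first a point with $|\delta_j-\eta|<\kappa$ for some $j\in J$. Put $\tau=\delta_j+(l+2)\kappa$, so that $\tau\ge\gamma+\kappa$. There is $\xi$, in a fixed finite set of representatives of $p^{-\kappa}\Z_p/p^{(l+2)\kappa}\Z_p$, such that $h=c_o+\xi(c_j-c_o)$ satisfies $v(z-h)\ge\tau$. Consequently $v(h-c_i)\le\tau-\kappa$ for all $i$. For each of the $O(m)$ pairs $(j,\xi)$, regard $h$ and $\tau$ as functions of $u$. Cover $M^e$ by $O(m^{e+\eps})$ sets $\sigma'$ on which $A_i$, $\chi(h-c_i)$ and the condition $v(h-c_i)\le\tau-\kappa$ are constant for all $i\in J$. For each $\sigma'$ on which all these conditions hold, take
\[
\Delta_2=\{(u,z):u\in\sigma',\ v(z-h)\ge\tau\}.
\]
On this set $\chi(z-c_i)=\chi(h-c_i)$ for all $i\in J$, by \eqref{E:color}.

At every other point, $|\delta_j-\eta|\ge\kappa$ for all $j\in J$. Let $j\in J$ have the largest $\delta_j$ below $\eta$. If there is none, use a dummy index $j$ with $\delta_j=-\infty$. For each of the at most $m+1$ values of $j$, Theorem \ref{T:sep} covers $M^e$ by $O(m^{e+\eps})$ sets $\sigma'$ on which the following are constant: $A_i$, $\chi(c_o-c_i)$ and the condition $\delta_i\le\delta_j$, for all $i\in J$; and the least $j'\in J$ minimizing $\delta_{j'}$ subject to $\delta_{j'}>\delta_j$. For each color $\lambda$ take
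\[
\Delta_2=\{(u,z):u\in\sigma',\ \delta_j+\kappa\le\eta\le\delta_{j'}-\kappa,\ \chi(z-c_o)=\lambda\},
\]
where the second inequality is omitted if $j'$ does not exist. On this set, for $i\in J$, the color $\chi(z-c_i)$ is $\chi(c_o-c_i)$ if $\delta_i\le\delta_j$ and is $\lambda$ otherwise.

No index is active on $\Delta_1\cap\Delta_2$. For a suitable $\Delta_2$, the mass of this set is at least a constant times
\[
(\log n)^{-1}\,(w/n)^{e+1+\eps}\,(wn^\eps\log n)^{-e-1-\eps},
\]
which is of the required size. The definable family containing $\Delta_1\cap\Delta_2$ does not depend on $\eps$, because $\xi$ and $p^{(l+2)\kappa}$ enter only as parameters.
\end{proof}

\section{The relation with other combinatorial bounds}\label{S:rel}

\subsection{Cuttings and incidences}
Lemma \ref{L:cut} and the results of Section \ref{S:main} yield:

\begin{cor}\label{C:cut}
Let $\M$ be $\Q_p$ or have a weakly o-minimal theory. Given $n$ members of a definable family of subsets of $M^d$ and $r\ge1$, there is a cover of $M^d$ by $O(r^{d+\eps})$ uniformly definable sets, each crossed by at most $n/r$ of them. In the weakly o-minimal case it is a partition.
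\end{cor}

The next bound was proved for semialgebraic relations in \cite{FPSSZ17}. In o-minimal expansions of fields it was known for $d_1=d_2=2$ \cite{BR18,CGS20}, and in higher dimensions with $2d_1-2$ in place of $d_1$ \cite{CGS20}. The deduction from a cutting lemma follows \cite{CGS20}.

\begin{cor}\label{C:zar}
Let the theory of $\M$ be weakly o-minimal, let $E\subset M^{d_1}\times M^{d_2}$ be definable with $d_1,d_2\ge2$, and fix $s$. If $|P|=m$, $|Q|=n$ and $E\cap(P\times Q)$ contains no complete bipartite graph $K_{s,s}$, then
\[
|E\cap(P\times Q)|=O\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}+\eps}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big).
\]
\end{cor}
\begin{proof}
Write $d=d_2$ and let $t>d_1$. The sets $E^q$ have $O(z^d)$ traces on any $z$ points \cite[\S6]{ADHMS16}. By \cite[Thm.\,2.1]{FPSSZ17}, it follows that
\begin{equation}\label{E:kst}
|E\cap(P'\times Q')|=O(|P'|\,|Q'|^{1-1/d}+|Q'|)\qquad\text{for }P'\subset P,\ Q'\subset Q.
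\end{equation}
Let $Cr^t$, with $C\ge1$, bound the size of the partitions in Corollary \ref{C:cut}, and put $w_0=(sC)^d$. If $m\le n^{1/d}$ or $n\le w_0$, then there are $O(m+n)$ edges.

Otherwise put $w=\max\{w_0,(n^t/m)^{d/(td-1)}\}$, so that $w\le n$. Apply Corollary \ref{C:cut} with $r=n/w$ to the sets $E^q$, $q\in Q$. Some piece contains a set $P'\subset P$ with
\[
|P'|\ge m/(Cr^t)\ge w^{1/d}/C\ge s.
\]
This piece is contained in $E^q$ for fewer than $s$ elements $q$, and it is crossed by $E^q$ for at most $w$ of them. By \eqref{E:kst}, some point of $P'$ has degree $O(w^{1-1/d})$. Delete it, and repeat until at most $n^{1/d}$ points remain. The total number of edges is
\[
O\Big(n+\sum_{j\le m}\big(1+(n^t/j)^{\frac{d-1}{td-1}}\big)\Big)=O\Big(m^{\frac{d(t-1)}{td-1}}n^{\frac{t(d-1)}{td-1}}+m+n\Big).
\]
The exponent of $n$ decreases with $t$, so it remains to take $t$ close to $d_1$.
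\end{proof}

\subsection{Overlays of lower envelopes}
The lower envelope of $n$ semialgebraic functions of $d$ variables, of bounded complexity, has $O(n^{d+\eps})$ faces \cite{Sha94}. The same bound was conjectured for the overlay of the projections of several envelopes. It was proved for $d=2$ in \cite{ASS96} and for $d=3$ in \cite{KS03}.

\begin{cor}\label{C:overlay}
Let $\M$ be o-minimal and fix $a\ge1$ and $q\ge2$. Let $F_1,\dots,F_a$ be sets of at most $n$ partial functions $M^d\to M$ from a definable family. Assume that no $q$ members of the same $F_j$ agree at a point. Then $M^d$ has a partition into $O(n^{d+\eps})$ uniformly definable cells, on each of which the set of functions attaining the minimum of $F_j$ is constant for every $j$.
\end{cor}
\begin{proof}
For $f\in F_j$, let $U_{j,f}$ be the set where $f$ is defined and attains the minimum of $F_j$. Any $k=a(q-1)+1$ of these regions include $q$ coming from functions $f_1,\dots,f_q$ of the same $F_j$. Let $S_l$ be the set where $f_l$ is defined and is minimal among $f_1,\dots,f_q$. Then $U_{j,f_l}\subset S_l$ and $S_1\cap\dots\cap S_q=\emptyset$. Using $M^d$ as separator for the other regions, we see that the family is $k$-separated.

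On each piece given by Theorem \ref{T:sep}, fewer than $k$ functions ever attain a minimum. Decompose the piece into boundedly many cells, compatibly with the domains of these functions and with the comparisons between them.
\end{proof}

\subsection{The vertical decomposition}
We recall the construction in its geometric form (see \cite{SA95,Kol04}). Let $Y$ be an open cell of an arrangement in $\R^d$. Through each point of $Y$ draw the maximal segment in $Y$ parallel to the last axis. The points whose segments end in the interior of a given facet at the top, and of a given facet at the bottom, form a \emph{prism}. Each prism is projected to $\R^{d-1}$. Its projection is decomposed recursively with respect to its own facets, and the pieces are lifted back. Splitting the prisms into connected components, as is customary, can only increase the count.

\begin{prop}\label{P:vd}
Let $d\ge3$. For every $n$ there is an arrangement of $O(n)$ hypersurfaces of degree at most two in $\R^d$, with a cell whose vertical decomposition has at least $n^{2d-4}$ cells.
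\end{prop}
\begin{proof}
Let $\psi_i(y)=(2ny-2i+1)^2$ for $1\le i\le n$, and let $\psi=\min\{1,\psi_1,\dots,\psi_n\}$. This function is $4n$-Lipschitz. On $I_i=(\frac{i-1}{n},\frac in)$ the minimum is attained only by $\psi_i$, and $\psi(I_i)=[0,1)$. Write $\psi^j$ for the $j$-th iterate. For every sequence $\mathbf i\in\{1,\dots,n\}^j$, the open set
\[
I_{\mathbf i}=\{s:\psi^{l-1}(s)\in I_{i_l}\text{ for }1\le l\le j\}
\]
is therefore nonempty.

Put $k=d-2$, $L=5n$, $W_1=1$ and $W_{j+1}=L(W_j+2)$. Use the coordinates $(s,t,z_k,\dots,z_1)$, so that $z_1$ is eliminated first. Define linear forms $y_1=z_1$ and $y_j=z_j+Ly_{j-1}$. For $j\ge2$ the functions
\[
\Phi_j(y)=W_j+\psi(y-W_{j-1})-Ly,\qquad\Psi_j(y)=-\Phi_j(-y)
\]
are strictly decreasing, and $\Psi_j<\Phi_j$. Let $Y$ be given by $0<s,t<1$ and
\[
-W_1-\psi(t)<z_1<W_1+\psi(s),\qquad\Psi_j(y_{j-1})<z_j<\Phi_j(y_{j-1})\quad(2\le j\le k).
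\]
It is connected and is defined by $2k(n+1)+4$ strict inequalities of degree at most two. Hence it is a cell of the corresponding arrangement.

Put $a_j=W_j+\psi^j$. For $1\le j\le k$ and $\mathbf i,\mathbf i'\in\{1,\dots,n\}^j$, let $Y_j(\mathbf i,\mathbf i')$ be the set of all $(s,t,z_k,\dots,z_{j+1})$ with $s\in I_{\mathbf i}$, $t\in I_{\mathbf i'}$ and
\[
\Psi_l(y^-_{l-1})<z_l<\Phi_l(y^+_{l-1})\qquad(j<l\le k).
\]
Here $y_j^+=a_j(s)$, $y_j^-=-a_j(t)$ and $y_l^\pm=z_l+Ly_{l-1}^\pm$ for $l>j$. We claim that $Y_j(\mathbf i,\mathbf i')$ is the projection of a prism of the set $Y_{j-1}$ indexed by the truncations of $\mathbf i$ and $\mathbf i'$. For $j=1$ we take $Y_0=Y$, with $y_l^\pm=y_l$.

In $Y_{j-1}$ the inequalities with index $j$ read
\[
-a_j(t)+La_{j-1}(t)<z_j<a_j(s)-La_{j-1}(s),
\]
where $a_0=0$. They define an interval containing $0$. At its upper end $y_j^+=a_j(s)$, and at its lower end $y_j^-=-a_j(t)$. The ends lie on the hypersurfaces given by $\psi_{i_j}$ and $\psi_{i'_j}$ according as $\psi^{j-1}(s)\in I_{i_j}$ and $\psi^{j-1}(t)\in I_{i'_j}$. Now every $y_l^\pm$ with $l\ge j$ increases with $z_j$, and the functions $\Phi_l$ and $\Psi_l$ decrease. So the upper inequalities with index $l>j$ hold on the whole closed interval exactly when they hold at its upper end. Likewise, the lower ones hold on it exactly when they hold at its lower end. These are the conditions defining $Y_j(\mathbf i,\mathbf i')$, which proves the claim.

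Different choices of $(i_j,i'_j)$ give different prisms, and $Y_k(\mathbf i,\mathbf i')=I_{\mathbf i}\times I_{\mathbf i'}$ is nonempty. Hence the decomposition has at least $n^{2k}$ cells.
\end{proof}

In this example the top and the bottom of a prism each carry an independent chain of choices. The proof of Theorem \ref{T:wom} never pays for both: it chooses the bottom, and then obtains the top from Theorem \ref{T:sep} as part of the decomposition of the base.

We have not removed the factor $n^\eps$, and our induction uses the shape of the definable subsets of the line. We therefore ask:

\begin{quest}
Do $O(n^d)$ cells suffice in Corollary \ref{C:omin}? In an arbitrary distal theory, does every definable set of dp-rank $d$ have exponent $d$?
\end{quest}

\end{document}
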